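\documentclass[12pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath, amssymb, enumerate, times}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\del}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Si}{\Sigma}
\newcommand{\G}{\Gamma}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title{Orientable branch surfaces for 4-manifolds via Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show how to glue two achiral Lefschetz fibrations over the disk along a common open book so as to obtain a $5$-fold covering of $S^4$, branched over an oriented surface with nodes and cusps. Using this construction, we prove that a closed oriented $4$-manifold is a covering of $S^4$ branched over an embedded orientable surface if and only if its signature is zero, and that a simple covering with five sheets then exists. More generally, we realize every characteristic class of every closed oriented $4$-manifold as the ramification class of a simple covering of $S^4$, and we find the least possible numbers of nodes and cusps. It follows that a $4$-manifold of nonzero signature is a simple covering of $S^4$ branched over an immersed orientable surface exactly when it is indefinite and its signature is divisible by four.
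\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Hilden, Hirsch and Montesinos \cite{hil, hir, m1}, every closed oriented $3$-manifold is a simple $3$-fold covering of $S^3$ branched over a knot. In dimension four, building on work of Montesinos \cite{m2}, Piergallini \cite{p} proved that every closed, oriented, connected $4$-manifold $X$ is a simple $4$-fold covering of $S^4$ branched over an immersed surface. Iori and Piergallini \cite{ip} then removed the double points at the cost of a fifth sheet.

The branch surfaces in these theorems are not orientable in general, and there is a reason for this. An orientable surface embedded in $S^4$ has trivial normal bundle, so Viro's formula \cite{v} forces every covering branched over it to have signature $\sigma(X)=0$. This restriction is pointed out, for instance, in \cite{ip, kj}. It leaves open the question of which $4$-manifolds do arise from orientable surface links in $S^4$. Our main result is that the signature is the only obstruction.

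{\bf Theorem~\ref{thm: main}.} {\em For a smooth, closed, oriented, connected $4$-manifold $X$, the following are equivalent.
\begin{enumerate}[i)]
\item The signature of $X$ is zero.
\item $X$ is a covering of $S^4$ branched over an embedded orientable surface.
\item $X$ is a simple $5$-fold covering of $S^4$ branched over an embedded orientable surface.
\end{enumerate}}

The theorem applies, for example, to all rational homology $4$-spheres, all mapping tori and all real hyperbolic $4$-manifolds. The degree is the same as in the theorem of Iori and Piergallini, so orientability costs no additional sheet. No degree below four can work, because of $T^4$ \cite{be}; we do not consider degree four here.

As far as we know, the implication from i) to ii) was not known in any degree. The closest earlier result concerns doubles. Loi and Piergallini \cite{lp} represent achiral Lefschetz fibrations over $B^2$ with bounded fibers as coverings of $B^4$ branched over braided surfaces (see also \cite{apz}). Braided surfaces are orientable, so ii) holds for the double of a $4$-manifold built from $0$-, $1$- and $2$-handles. For a general $X$, the constructions in \cite{p, ip, pz} connect two coverings of $B^4$ by a sequence of moves on unoriented links in $S^3$, and give no control over orientations.

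We deduce Theorem~\ref{thm: main} from a statement which holds for any signature. Consider simple coverings $X \to S^4$ whose branch surface is oriented but may have nodes and cusps; we call these \emph{oriented coverings}. The ramification surface of such a covering is an oriented surface in $X$. Its Poincar\'e dual, the \emph{ramification class}, is characteristic, which means that it reduces to $w_2(X)$ modulo $2$.

{\bf Theorem~\ref{thm: general}.} {\em Let $X$ be a smooth, closed, oriented, connected $4$-manifold and let $c \in H^2(X;\Z)$ be characteristic. Then there is a $5$-fold oriented covering $X \to S^4$ with ramification class $c$ whose branch surface has exactly
$$\tfrac{1}{2}\,|3\sigma(X)+5c^2| \ \mbox{ nodes} \qquad \mbox{and} \qquad \tfrac{3}{2}\,|\sigma(X)+c^2| \ \mbox{ cusps}.$$
No oriented covering $X \to S^4$ with ramification class $c$, of any degree, has fewer nodes or fewer cusps.}

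In Section~\ref{sec: ex} we use this to decide which $4$-manifolds have oriented coverings with nodes only, and which have oriented coverings with cusps only.

Our strategy is taken from the work of Castro and Ozbagci \cite{co} on trisections. They cut a closed $4$-manifold into two achiral Lefschetz fibrations over $B^2$ with a common open book, convert each piece into a relative trisection by means of its vanishing cycles, and glue along the open book. For an arbitrary $4$-manifold, the splitting is provided by the contact-geometric argument of Etnyre and Fuller \cite{ef}. We convert the two pieces into coverings branched over braided surfaces instead.

The new difficulty lies in the gluing. Relative trisections can be glued as soon as their open books agree, whereas two coverings which induce the same open book may be branched over very different closed braids. We show that, with five sheets, the vanishing cycles can be lifted so that the two braids differ only by squares and cubes of half twists (Lemma~\ref{lem: section}). The reason is that the essential relations of the mapping class group occur in genus three, where the Riemann--Roch theorem controls the functions of degree five. The analogous moves for unoriented links are studied in \cite{a, bp}; by staying inside the braid group we keep the orientation. The squares and cubes produce nodes and cusps. Their signed numbers are determined by the signature and the ramification class, and we use the freedom in the splitting to prescribe this class. Singular points of opposite signs are then cancelled by the method of \cite{ip}.

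{\bf Conventions:} Manifolds are smooth, compact and oriented unless we say otherwise, and $4$-manifolds are connected except in Lemma~\ref{lem: count} and the discussion before it. Branch surfaces may be disconnected. We write $\Si_{g,1}$ for the genus $g$ surface with one boundary component, $\G_{g,1}$ for its mapping class group, and $D(\lambda)$ for the right-handed Dehn twist along $\lambda$.

\section{Gluing braided coverings} \label{sec: glue}

We begin with the terminology for branched coverings.

\begin{definition}
A branched covering $p: X \to Y$ of closed $4$-manifolds is \emph{branched over an embedded surface} if its branch set $B$ is a smoothly embedded, possibly nonorientable, closed surface, and near each point of $X$ the map has the form $(u,t) \mapsto (u^m,t)$, $m \geq 1$, in orientation-preserving complex charts. A branched covering is \emph{simple} if the monodromy of every meridian of $B$ is a transposition.
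\end{definition}

For a $d$-fold covering branched over an embedded surface, Viro's formula \cite{v} reads
\begin{equation} \label{eq: viro}
\sigma(X) = d\,\sigma(Y) - \sum_{m \geq 2} \frac{m^2-1}{3}\, e(R_m),
\end{equation}
where $R_m \subset X$ is the surface of points of local degree $m$, and $e$ is the normal Euler number.

We allow two kinds of singular points on the branch surface of a simple covering. A \emph{node} is a transverse double point at which the two branches have disjoint transpositions as monodromies. A \emph{cusp} is a point over a neighborhood of which the covering consists of unbranched sheets and one copy of the map
$$(u,t) \mapsto (z,t)=\big(\tfrac12 (u^3-3tu),\, t\big),$$
which is branched over $z^2=t^3$. Here the charts may reverse the orientations. In both cases the \emph{ramification surface} $R \subset X$, that is, the set of critical points of $p$, is smoothly embedded, and $R \to B$ is one-to-one except over the nodes.

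\begin{definition}
An \emph{oriented covering} is a simple covering whose branch surface $B$ is oriented, and is embedded except for finitely many nodes and cusps. We orient $R$ by $R \to B$ and call the Poincar\'e dual of $[R]$ the \emph{ramification class}. The sign of a node is its intersection sign. A cusp is positive or negative according to whether its link is the right- or the left-handed trefoil. We denote by $\nu$ and $\kappa$ the signed numbers of nodes and cusps.
\end{definition}

Next, let $\pi: W \to B^2$ be an achiral Lefschetz fibration with bounded fibers (see \cite{ef, gs}). Away from the critical points, the tangent planes to the fibers form an oriented plane field. Deleting finitely many interior points does not change $H^2(W;\Z)$, so we may define $K(\pi) \in H^2(W;\Z)$ to be minus the Euler class of this plane field. It reduces to $w_2(W)$ modulo $2$, since the complementary plane field is trivial.

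In order to pass from fibrations to coverings, we fix a covering of the fiber. Put $m=2g+4$, and let $q: \Si_{g,1} \to B^2$ be the simple $5$-fold covering with $m$ branch points on the real axis and with monodromies
$$(4\,5),\ (3\,4),\ (2\,3),\ \underbrace{(1\,2), \ldots, (1\,2)}_{2g+1}.$$
The product is a $5$-cycle and $5-m=1-2g$, so the total space is indeed $\Si_{g,1}$. A braid on $m$ strands, viewed as a mapping class of the disk, is \emph{liftable} if it lifts to a homeomorphism of $\Si_{g,1}$ fixing the boundary pointwise. Equivalently, it fixes the above sequence under the Hurwitz action. The liftable braids form a group $L_g$, and lifting defines a homomorphism $\theta: L_g \to \G_{g,1}$.

An arc joining two branch points determines two transpositions, namely the monodromies of the meridians of its endpoints, based at its midpoint. We say that the arc, and the right-handed half twist $x$ along it, have \emph{type} $1$, $2$ or $3$ according to whether these transpositions are equal, are disjoint, or have exactly one letter in common. The power $x^j$ is liftable precisely when $j$ is a multiple of the type (cf.\ \cite{bw, mp}). An arc of type $1$ is covered by a simple closed curve $\lambda$ and three arcs, and $\theta(x)=D(\lambda)$. For the other two types, a disk neighborhood of the arc is covered by disks, so the liftable powers of $x$ lie in $\ker \theta$.

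\begin{definition}
Let $N_g \subset \ker\theta$ be the subgroup generated by the squares of all half twists of type $2$ and the cubes of all half twists of type $3$. It is normal in $L_g$, since liftable braids preserve types.
\end{definition}

For $3$-fold coverings, the kernel of the lifting homomorphism has further generators \cite{bw}. With five sheets and small genus it does not.

\begin{lemma} \label{lem: small}
For $g=2$ and $g=3$, the homomorphism $\theta: L_g \to \G_{g,1}$ is onto and its kernel is $N_g$.
\end{lemma}

\begin{proof}
Let $\MM$ be the moduli space of triples $(C,o,v)$, where $C$ is a closed Riemann surface of genus $g$ and $v$ is a nonzero tangent vector at $o \in C$. Such triples have no automorphisms. Thus $\MM$ is a connected complex manifold of dimension $3g-1$ which carries a universal family, and $\pi_1(\MM)=\G_{g,1}$.

Let $\MM^\circ \subset \MM$ be the open set where $h^0(K_C-4o)=0$. If $g=2$, then $\MM^\circ=\MM$. If $g=3$, its complement is given by $K_C \sim 4o$, which means that $o$ is a Weierstrass point of a hyperelliptic curve or a hyperflex of a plane quartic. Such pairs $(C,o)$ form two $5$-dimensional families in the $7$-dimensional moduli space of pointed curves. So the complement of $\MM^\circ$ has complex codimension two, and in both cases $\pi_1(\MM^\circ)=\G_{g,1}$.

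Let $\HH$ be the space of quadruples $(C,o,v,f)$, where $f$ is a meromorphic function whose only pole is $o$, with leading term $\zeta^{-5}$ in a local coordinate satisfying $d\zeta(v)=1$. Outside $\MM^\circ$ there is no such function, since there $h^0(4o)=h^0(5o)=3$. Over $\MM^\circ$ the Riemann--Roch theorem gives $h^0(4o)=5-g$ and $h^0(5o)=6-g$. Hence $\HH$ is a bundle of affine spaces of dimension $5-g$ over $\MM^\circ$. In particular, it is a connected complex manifold with
$$\dim \HH = 2g+4=m \qquad \mbox{and} \qquad \pi_1(\HH)=\G_{g,1}.$$

Taking the finite critical values of $f$, with multiplicities, gives a holomorphic map $\Lambda: \HH \to \operatorname{Sym}^m \C$. Its fibers are finite by the Riemann existence theorem. Let $\HH^s \subset \HH$ be the set where the $m$ critical values are distinct. This is a Hurwitz space \cite{fu}: the map $\Lambda$ makes it an unbranched covering of the space of configurations of $m$ points in $\C$. The five choices of $v$ for a given $(C,f)$ correspond to the five sheets over a large positive real number, and the monodromy around $\infty$ then numbers the other sheets. So a fiber of this covering is the set of sequences of $m$ transpositions whose product is a fixed $5$-cycle, and the braid group acts by the Hurwitz action. With $q$ as base point, we get $\pi_1(\HH^s)=L_g$. The homomorphism $\pi_1(\HH^s) \to \pi_1(\HH)$ sends a loop to the monodromy of the corresponding family of surfaces, and therefore it is $\theta$ (cf.\ \cite{au}).

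Since $\HH^s$ is the complement of a hypersurface in $\HH$, it follows that $\theta$ is onto, and that its kernel is normally generated by meridians at generic points of the components of this hypersurface. As $\Lambda$ has finite fibers, the functions with at most $m-2$ distinct finite critical values form a set of codimension at least two. Hence at a generic point $f_0$ of the hypersurface exactly two critical values come together, and the meridian is a power $x^j$ of the half twist along a short arc between them. The preimage under $f_0$ of a small disk about the double value is a union of disks, and the same is true for nearby functions. So the arc has type $2$ or $3$, and it keeps its type when carried to the base point along a path in $\HH^s$. Since $x^j$ is liftable, it belongs to $N_g$.
\end{proof}

For larger genus we do not need to know the kernel. It is enough to choose the lifts of Dehn twists coherently.

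\begin{lemma} \label{lem: section}
For every $g \geq 3$ there is a homomorphism $s: \G_{g,1} \to L_g/N_g$ such that $\theta \circ s$ is the identity, and such that $s(D(\lambda))$ is represented by a half twist of type $1$ for every nonseparating curve $\lambda$.
\end{lemma}

\begin{proof}
Over a disk containing the first $8$ (resp.\ $10$) branch points, $q$ restricts to the covering defined above for genus $2$ (resp.\ $3$). This gives inclusions $\Si_{2,1} \subset \Si_{3,1} \subset \Si_{g,1}$ and $L_2 \subset L_3 \subset L_g$ which are compatible with $\theta$, and $N_3 \subset N_g$.

For $1 \leq i \leq 2g$, let $x_i$ be the half twist along the segment joining the branch points numbered $i+3$ and $i+4$. It has type $1$, and $\theta(x_i)=D(a_i)$, where $a_1, \ldots, a_{2g}$ is a chain of curves. We have $x_1, \ldots, x_4 \in L_2$ and $x_5, x_6 \in L_3$. Let $a_0 \subset \Si_{2,1}$ be the remaining Humphries curve. It is a boundary component of a neighborhood of $a_1 \cup a_2 \cup a_3$, it meets $a_4$ once, and it misses the other curves of the chain. By Lemma~\ref{lem: small} there is some $y \in L_2$ such that $\theta(y)$ takes $a_1$ to $a_0$. We set $x_0=yx_1y^{-1} \in L_2$, so that $\theta(x_0)=D(a_0)$.

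Wajnryb's presentation of $\G_{g,1}$ (see \cite{w} and \cite[Theorem 5.3]{fm}) has generators $D(a_0), \ldots, D(a_{2g})$. Its relations are the commutation relations for disjoint curves, the braid relations for curves meeting once, and a chain relation and a lantern relation, the last two involving only $a_0, \ldots, a_6$. We claim that $x_0, \ldots, x_{2g}$ satisfy all of these modulo $N_g$.

A relation which involves only $a_0, \ldots, a_6$ already holds in $\G_{3,1}$. The corresponding word in $x_0, \ldots, x_6$ thus lies in the kernel of $L_3 \to \G_{3,1}$, which is $N_3$ by Lemma~\ref{lem: small}. Every other relation is a commutation or braid relation between $a_i$ and $a_j$ with $j \geq 7$, and it holds in the braid group itself. For $i \geq 1$ it is one of Artin's relations, while $x_0$ commutes with $x_j$ because their supports are disjoint.

So $D(a_i) \mapsto x_iN_g$ defines a homomorphism $s$, and $\theta \circ s$ is the identity. Any nonseparating curve has the form $\lambda=\phi(a_1)$ with $\phi \in \G_{g,1}$. If $y' \in L_g$ represents $s(\phi)$, then the half twist $y'x_1y'^{-1}$ represents $s(D(\lambda))$.
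\end{proof}

We can now glue. As usual, $\overline{V}$ denotes $V$ with the opposite orientation.

\begin{proposition} \label{prop: glue}
Let $\pi_W: W \to B^2$ and $\pi_V: V \to B^2$ be achiral Lefschetz fibrations with fiber $\Si_{g,1}$, $g \geq 3$, all of whose vanishing cycles are nonseparating. Suppose that $X = W \cup_\del \overline{V}$ is obtained by an identification of the boundaries which matches the two induced open books. Then there is a $5$-fold oriented covering $X \to S^4$ whose ramification class restricts to $K(\pi_W)$ on $W$.
\end{proposition}

\begin{proof}
Gluing $W$ to $\overline{V}$ only along the parts lying over $\del B^2$ gives an achiral Lefschetz fibration $Z \to S^2$ with $\del Z = S^2 \times \del\Si_{g,1}$, in which $W$ lies over the northern hemisphere. As observed in \cite{ef}, we have $X = Z \cup (B^3 \times S^1)$, the second piece being a neighborhood of the binding. The monodromy of $Z$ is a relation
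$$D(\lambda_1)^{\varepsilon_1} \cdots D(\lambda_n)^{\varepsilon_n} = 1 \in \G_{g,1}, \qquad \varepsilon_i=\pm 1.$$
This relation determines the fibration, since the components of the group of diffeomorphisms of $\Si_{g,1}$ fixing the boundary are contractible \cite{es}.

Let $h_i$ be a half twist of type $1$ representing $s(D(\lambda_i))$. By Lemma~\ref{lem: section}, the product $h_1^{\varepsilon_1} \cdots h_n^{\varepsilon_n}$ belongs to $N_g$. Hence there is a relation
\begin{equation} \label{eq: braid}
h_1^{\varepsilon_1} \cdots h_n^{\varepsilon_n}\, k_1 \cdots k_r = 1
\end{equation}
in the braid group, in which every factor has the form $x^{\pm a}$ for a half twist $x$ of type $a$, and $a \in \{2,3\}$ for the factors $k_j$.

We use \eqref{eq: braid} as the braid monodromy of a surface $B \subset S^2 \times B^2$. Choose a small disk in $S^2$ for each factor, the first $n$ of them about the critical values of $Z \to S^2$. Since the product is trivial, the complement of these disks maps to the configuration space of $m$ points in the interior of $B^2$ with the prescribed monodromies. This defines $B$ over the complement. Over the disk of a factor $x^{a}$ (resp.\ $x^{-a}$), we extend two of the sheets by the model $z^2=t^a$ (resp.\ $z^2=\bar{t}^{\,a}$) and the others as disjoint sections. Here $t$ and $z$ are coordinates on the base and the fiber. Then $B$ is a closed surface, with a node for each factor with $a=2$, a cusp for each factor with $a=3$, and no other singular points. The projection to $S^2$ orients $B$. This orientation extends over the points with $a=1$, since the projection has an ordinary branch point there.

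By the Zariski--van Kampen theorem, the fundamental group of $(S^2 \times B^2) \setminus B$ is generated by the meridians in one fiber. Each factor contributes one relation between the two meridians $\mu, \mu'$ at the ends of its arc: $\mu=\mu'$, $\mu\mu'=\mu'\mu$ or $\mu\mu'\mu=\mu'\mu\mu'$, for $a=1$, $2$ or $3$ respectively. The monodromy of $q$ respects these relations by the definition of type. So $q$ extends to a simple $5$-fold covering
$$(\pi', F): Z' \to S^2 \times B^2$$
branched over $B$. Near the special points of the positive models, the ramified sheets of $Z'$ are given by
$$u^2=z^2-t, \qquad u^2=z \pm t, \qquad z=\tfrac12(u^3-3tu),$$
for $a=1,2,3$ respectively; for the negative models we replace $t$ by $\bar t$. In the first case $\pi'$ has a Lefschetz critical point, whose sign is that of the exponent. In the other two cases $(u,t)$ are coordinates on $Z'$, and $\pi'$ is a submersion. Thus $\pi'$ is an achiral Lefschetz fibration. Its monodromy is the image of \eqref{eq: braid} under $\theta$, so we may identify it with $Z \to S^2$.

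Over $S^2 \times \del B^2$ we have the connected unbranched $5$-fold covering, which extends to an unbranched covering $B^3 \times S^1 \to B^3 \times S^1$. We obtain an oriented covering of $S^4=(S^2 \times B^2) \cup (B^3 \times S^1)$. Every diffeomorphism of $S^2 \times S^1$ extends over $B^3 \times S^1$ \cite{lapo}, so the identification $Z'=Z$ extends to an identification of the total space with $X$.

Finally, the gradient of $\operatorname{Re} F$ along the fibers of $\pi_W$ is a section of the plane field tangent to the fibers, and it vanishes exactly on $R$. Except at finitely many points, $R$ is transverse to the fibers, meets them positively, and $F$ has the form $u \mapsto u^2$ on the fiber. The gradient of $\operatorname{Re} u^2$ has index $-1$. Hence the Euler class of the plane field is dual to $-[R \cap W]$, which is the last assertion.
\end{proof}

\begin{remark}
If $X$ is the double of $W$, we can use the same half twists on both sides. They cancel in \eqref{eq: braid}, no factors $k_j$ are needed, and $B$ is embedded. This is the case covered by \cite{lp}, where three sheets are enough.
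\end{remark}

\section{Cancelling nodes and cusps} \label{sec: cancel}

In this section we compute the signed numbers of nodes and cusps of an oriented covering, and we show that singular points of opposite signs can be removed. Both arguments use the following operation.

Let $p: X \to Y$ be an oriented covering of closed $4$-manifolds. Let $y_+$ and $y_-$ be two nodes, or two cusps, of opposite signs, with small ball neighborhoods $U_+$ and $U_-$. The links $B \cap \del U_\pm$ are Hopf links or trefoils which are mirror images of each other, and they are invertible. So there is an orientation-reversing diffeomorphism $\rho: \del U_+ \to \del U_-$ which takes one link to the other and reverses its orientation. The monodromy at a node or a cusp is unique up to the numbering of the sheets, and therefore $\rho$ lifts to a diffeomorphism $\widetilde{\rho}$ of the preimages. We delete the interiors of $U_\pm$ and of their preimages, and identify the boundaries by $\rho$ and $\widetilde{\rho}$. The result is an oriented covering with two fewer singular points, which we say is obtained by \emph{joining} $y_+$ to $y_-$.

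Since $p^{-1}(U_\pm)$ is a union of balls, both $X$ and $Y$ change by surgeries on $0$-spheres. Such surgeries preserve the second homology and the intersection form. They also preserve the classes $[B]$ and $[R]$. Indeed, we may replace the parts of these surfaces inside the deleted balls by Seifert surfaces in the boundary spheres, chosen so that they cancel under the identification.

\begin{lemma} \label{lem: count}
The ramification class $c$ of an oriented covering $X \to S^4$ is characteristic, and
$$\nu=-\tfrac12\big(3\sigma(X)+5c^2\big), \qquad \kappa=\tfrac32\big(\sigma(X)+c^2\big).$$
\end{lemma}

\begin{proof}
The spin structure of $S^4$ pulls back to $X \setminus R$. Near a generic point of $R$ the derivative of the covering is $\operatorname{diag}(2u,1)$, and along a meridian of $R$ this loop generates $\pi_1(GL^+(4,\mathbb{R}))$. So the spin structure extends across no component of $R$, and $R$ is dual to $w_2(X)$.

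For a $d$-fold oriented covering $p: X \to Y$ of arbitrary closed $4$-manifolds, we set
$$\alpha(p)=\sigma(X)-d\,\sigma(Y)+\tfrac12[B]^2, \qquad \beta(p)=[R]^2-\tfrac12[B]^2.$$
The four numbers $\alpha, \beta, \nu, \kappa$ do not change when an unbranched copy of $Y$ is added to $X$. So we can bring any coverings to a common degree and take their disjoint union, and then the four numbers add. They change sign when the orientations of $X$ and $Y$ are reversed, and they are preserved by joining.

If $B$ is embedded, its normal bundle pulls back to the square of the normal bundle of $R$. Hence $\beta=0$, and then $\alpha=0$ by \eqref{eq: viro}. By joining, we conclude that $\alpha=\beta=0$ whenever $\nu=\kappa=0$.

We now evaluate two holomorphic examples. Let $p_1$ be the $4$-fold covering of $\cp$ by two copies of $S^2 \times S^2$, each of them a double covering branched over a conic, the two conics being transverse. Here $[B]^2=16$ and $[R]^2=2+2$, so
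$$(\nu,\kappa,\alpha,\beta)=(4,0,4,-4).$$
Let $p_2$ be a generic projection of a smooth cubic surface to $\cp$. It has degree $3$ and is branched over a sextic with six cusps and no nodes. The cubic surface has signature $-5$, and $R$ is cut out by a quadric. Thus $[B]^2=36$, $[R]^2=12$, and
$$(\nu,\kappa,\alpha,\beta)=(0,6,10,-6).$$

Given $p$, take the disjoint union of $12$ copies of $p$, $-3\nu$ copies of $p_1$ and $-2\kappa$ copies of $p_2$, where a negative number of copies indicates reversed orientations. Both signed numbers of this union vanish, and therefore
$$\alpha(p)=\nu+\tfrac53\kappa, \qquad \beta(p)=-\nu-\kappa.$$
For $Y=S^4$ these equations say that $\sigma(X)=\nu+\frac53\kappa$ and $c^2=-\nu-\kappa$. Solving for $\nu$ and $\kappa$ gives the lemma.
\end{proof}

Joining changes both manifolds. Iori and Piergallini \cite{ip} discovered that the change can be undone with the help of a sheet which is not involved in the singularity. The next lemma is a version of their argument. We include the proof because we have to keep track of the orientation and of the ramification class.

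\begin{lemma} \label{lem: cancel}
Suppose that a $5$-fold oriented covering $p: X \to S^4$ has two nodes, or two cusps, of opposite signs. Then there is a $5$-fold oriented covering $X \to S^4$ with the same ramification class, in which these two singular points are absent and the others are unchanged.
\end{lemma}

\begin{proof}
Let $y_\pm$, $U_\pm$, $\rho$ and $\widetilde\rho$ be as above. Choose an embedded arc $\gamma$, outside $B$ and the interiors of $U_\pm$, from a point of $\del U_+$ to its image under $\rho$. We number its lifts $\gamma_1, \ldots, \gamma_5$ by their initial points, in such a way that the three components of $p^{-1}(U_+)$ contain the initial points
$$\{1,2\},\ \{3,4\},\ \{5\} \ \mbox{ for a node}, \qquad \{1,2,3\},\ \{4\},\ \{5\} \ \mbox{ for a cusp}.$$

We first add two spheres to the branch surface. Given a small $3$-ball $\Delta \subset S^4 \setminus B$, we can cut $X$ open along two of its lifts and reglue them crosswise. This gives a simple covering branched over $B \cup \del\Delta$, and we orient $\del \Delta$ arbitrarily. Cutting along a $3$-ball amounts to deleting an open $4$-ball, so the total space changes by a surgery on a $0$-sphere. The belt sphere of this surgery is a $3$-sphere which doubly covers $\Delta$ and contains the new component of the ramification surface.

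Let $\Delta_1$ and $\Delta_2$ be disjoint small $3$-balls which $\gamma$ crosses once each, in this order. At $\Delta_1$ we reglue the two sheets containing $\gamma_1$ and $\gamma_5$. In the new covering, with the lifts still numbered by their initial points, we reglue at $\Delta_2$ the two sheets containing $\gamma_3$ and $\gamma_5$. Let $T_1$ and $T_2$ be the belt spheres. These two steps permute the endpoints of the lifts by a $3$-cycle which does not depend on $\gamma$. Now the monodromy group of $p$ is transitive and generated by transpositions, so it is the full symmetric group. We may therefore choose $\gamma$ from the start so that, after the regluing, each $\gamma_i$ ends at the image of its initial point under $\widetilde\rho$.

Next we join $y_+$ to $y_-$. The base becomes $S^1 \times S^3$, and the total space undergoes three more surgeries on $0$-spheres. Let $A$, $A'$, $A''$ be their belt spheres, in the order of the three components listed above. The arc $\gamma$ closes up to a circle which misses the branch surface and is covered by five circles, again denoted by $\gamma_i$. We perform surgery on $\gamma$, with any framing, and on its five lifts. Since $\gamma$ meets the belt sphere in the base once, the base becomes $S^4$ again. We obtain an oriented covering $X' \to S^4$ with the required singular points.

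It remains to identify $X'$. The trace of all the surgeries is a cobordism from $X$ to $X'$ with five $1$-handles and five $2$-handles. The attaching circles meet the belt spheres as follows, each intersection being a single transverse point.
$$\begin{array}{c|c|c|c|c|c}
\mbox{circle} & \gamma_5 & \gamma_3 & \gamma_1 & \gamma_4 & \gamma_2 \\ \hline
\mbox{node} & A'',\, T_2,\, T_1 & T_2,\, A' & T_1,\, A & A' & A \\
\mbox{cusp} & A'',\, T_2,\, T_1 & T_2,\, A & T_1,\, A & A' & A
\end{array}$$
Hence we can cancel the pairs $(\gamma_5,A'')$, $(\gamma_3,T_2)$, $(\gamma_1,T_1)$, $(\gamma_4,A')$ and $(\gamma_2,A)$ in this order; at each step the belt sphere meets no other remaining circle. So the cobordism is a product.

The two added components of the ramification surface bound in $T_1$ and $T_2$. The rest of it is homologous to $R$ in the cobordism, by the discussion of joining and because the circles $\gamma_i$ miss it. Thus the product structure gives an orientation-preserving diffeomorphism $X \to X'$ which matches the ramification classes.
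\end{proof}

\section{Covering closed $4$-manifolds} \label{sec: main}

To apply Proposition~\ref{prop: glue} we need a splitting of $X$ with a prescribed class $K(\pi_W)$. The following lemma is the decomposition theorem of Etnyre and Fuller \cite{ef}, with one additional choice made in their proof.

\begin{lemma} \label{lem: split}
Let $X$ be a closed $4$-manifold and let $c \in H^2(X;\Z)$ be characteristic. Then there is a decomposition $X=W \cup_\del \overline{V}$ satisfying the hypotheses of Proposition~\ref{prop: glue}, such that $K(\pi_W)=c|_W$ and the restriction $H^2(X;\Z) \to H^2(W;\Z)$ is injective.
\end{lemma}

\begin{proof}
Fix a handle decomposition of $X$ with one $0$-handle and one $4$-handle. Let $W$ be the union of the handles of index at most two, and let $\overline V$ be the union of the others. Then $V \cong \natural^k (S^1 \times B^3)$, and $M=\del W=\del V$ has torsion-free homology. The restriction is injective because $H^2(X,W;\Z)=0$. We give $V$ a product fibration $\pi_V$. By a theorem of Harer \cite{h} (see also \cite{ef}), $W$ admits an achiral Lefschetz fibration $\pi_W$ over $B^2$ with bounded fiber $P$.

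Recall that a stabilization attaches a $1$-handle to the fiber and adds a positive or negative vanishing cycle which runs over it once. It plumbs a Hopf band to the open book, and every Hopf plumbing arises in this way. It changes neither the total space nor the class $K$, since the new fibration contains the old one as a deformation retract.

We first adjust $K(\pi_W)$. Fix a trivialization of $TP$. Up to an overall sign, $K(\pi_W)$ is represented by the cocycle whose value on the $2$-handle attached along a vanishing cycle $\lambda$ is the rotation number of $\lambda$. Suppose that one side of $\lambda$ is connected to $\del P$ by an arc in $P \setminus \lambda$. Following \cite{ef}, we stabilize once positively and once negatively along trivial arcs near the end of this arc, and we slide the handle of $\lambda$ over the two new $2$-handles along parallel copies of the arc. The new attaching circle $\lambda'$ lies on a page. The two slides change the framing relative to the page by opposite amounts, so we again have an achiral Lefschetz fibration on $W$. Extend the trivialization so that the two stabilizing curves have rotation number zero. Then the rotation numbers of $\lambda'$ and $\lambda$ differ by $2$ or by $-2$, depending on the side we used. So $K(\pi_W)$ changes by plus or minus twice the class dual to the handle of $\lambda$.

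At least one side of $\lambda$ is always available. The curve $\lambda'$ is homologically nontrivial in the new fiber, so both of its sides are available. After applying the move once to each of the original vanishing cycles, we may therefore assume that all vanishing cycles are homologically nontrivial, and we may apply it with either sign from then on. The classes dual to the $2$-handles generate $H^2(W;\Z)$, so we can change $K(\pi_W)$ by any element of $2H^2(W;\Z)$. Both $K(\pi_W)$ and $c|_W$ reduce to $w_2(W)$, and hence we can arrange that $K(\pi_W)=c|_W$.

Next we match the open books. The plane field associated with the open book of a fibration $\pi$ has Euler class $-K(\pi)|_M$ (cf.\ \cite{ef}). Since $H^2(V;\Z)=0$, we have $K(\pi_V)=0$ and $c|_M=0$. So both plane fields have Euler class zero. The primary obstruction to a homotopy between them is thus of order at most two, and hence it vanishes. By a theorem of Giroux and Goodman \cite{gg}, two open books whose plane fields have vanishing primary obstruction become isotopic after positive and negative Hopf plumbings. We perform the corresponding stabilizations of $\pi_W$ and $\pi_V$. Further simultaneous stabilizations make the binding connected and the genus at least three.

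Stabilizing keeps the old vanishing cycles homologically nontrivial, and the new ones are nontrivial as well. On a surface with connected boundary, such curves are nonseparating.
\end{proof}

\begin{theorem} \label{thm: general}
Let $X$ be a smooth, closed, oriented, connected $4$-manifold and let $c \in H^2(X;\Z)$ be characteristic. Then there is a $5$-fold oriented covering $X \to S^4$ with ramification class $c$ whose branch surface has exactly
$$\tfrac{1}{2}\,|3\sigma(X)+5c^2| \ \mbox{ nodes} \qquad \mbox{and} \qquad \tfrac{3}{2}\,|\sigma(X)+c^2| \ \mbox{ cusps}.$$
No oriented covering $X \to S^4$ with ramification class $c$, of any degree, has fewer nodes or fewer cusps.
\end{theorem}

\begin{proof}
We split $X$ by Lemma~\ref{lem: split} and glue by Proposition~\ref{prop: glue}. This gives a $5$-fold oriented covering whose ramification class agrees with $c$ on $W$, and hence equals $c$. We apply Lemma~\ref{lem: cancel} until all the nodes have the same sign and all the cusps have the same sign. There are then $|\nu|$ nodes and $|\kappa|$ cusps, where $\nu$ and $\kappa$ are given by Lemma~\ref{lem: count}. By the same lemma, any oriented covering with ramification class $c$ has these signed numbers, which proves the last statement.
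\end{proof}

The remaining ingredient is a standard fact about intersection forms (cf.\ \cite{gs}).

\begin{lemma} \label{lem: squares}
Every closed $4$-manifold $X$ has a characteristic class, and every such class satisfies $c^2 \equiv \sigma(X)$ modulo $8$. If $X$ is indefinite, then every integer congruent to $\sigma(X)$ modulo $8$ is the square of a characteristic class.
\end{lemma}

\begin{proof}
The first sentence combines the existence of spin$^c$ structures with van der Blij's lemma. Since we may add to $c$ any element of $2H^2(X;\Z)$, every characteristic vector of the lattice $H^2(X;\Z)/\mbox{torsion}$ comes from a characteristic class. An odd indefinite unimodular form is diagonal. The vector with coordinate $2k+1$ on one positive generator, $2k-1$ on one negative generator and $1$ on all the others is characteristic, with square $\sigma(X)+8k$. An even indefinite unimodular form has signature divisible by $8$ and a hyperbolic summand, with standard basis $e,f$ say. The vector $2e+2kf$ is characteristic, with square $8k$.
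\end{proof}

\begin{theorem} \label{thm: main}
For a smooth, closed, oriented, connected $4$-manifold $X$, the following are equivalent.
\begin{enumerate}[i)]
\item The signature of $X$ is zero.
\item $X$ is a covering of $S^4$ branched over an embedded orientable surface.
\item $X$ is a simple $5$-fold covering of $S^4$ branched over an embedded orientable surface.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $\sigma(X)=0$. Then either $X$ is indefinite or $b_2(X)=0$, and in both cases Lemma~\ref{lem: squares} provides a characteristic class with $c^2=0$. The covering given by Theorem~\ref{thm: general} has neither nodes nor cusps. So i) implies iii), which clearly implies ii).

Suppose that ii) holds. Each component of the branch surface is orientable and null-homologous, so its normal Euler number is zero. Its normal bundle pulls back to the $m$-th power of the normal bundle of any component of $R_m$ lying over it. Hence $e(R_m)=0$ for all $m$, and $\sigma(X)=0$ by \eqref{eq: viro}.
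\end{proof}

\begin{remark}
Adding a trivial sheet adds a split unknotted sphere to the branch surface, so every degree $d \geq 5$ occurs in iii). If $X$ is spin and $\sigma(X)=0$, we may take $c=0$, and then the ramification surface is null-homologous.
\end{remark}

\begin{remark}
Contact geometry enters through the theorem of Giroux and Goodman, which rests on Eliashberg's classification of overtwisted contact structures and on Giroux's stabilization theorem. It also gives an independent check of the constants in Lemma~\ref{lem: count}. The exponent sum in \eqref{eq: braid} is zero, so the lemma yields
$$\varepsilon_1+\cdots+\varepsilon_n=-2\nu-3\kappa=\tfrac12\big(c^2-3\sigma(X)\big).$$
The same identity results from computing the invariant $d_3$ of the common open book from each of its two sides, using the formula in \cite{ef}.
\end{remark}

\section{Manifolds with nonzero signature} \label{sec: ex}

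When $\sigma(X) \neq 0$, an orientable branch surface must be singular. Theorem~\ref{thm: general} tells us when a single kind of singular point is enough.

\subsection{Immersed branch surfaces}
Every closed $4$-manifold is a simple covering of $S^4$ branched over an immersed surface \cite{p}. Requiring this surface to be orientable is a real restriction.

\begin{corollary} \label{cor: nodes}
A closed $4$-manifold $X$ with $\sigma(X) \neq 0$ is a simple covering of $S^4$ branched over an immersed orientable surface with only nodes if and only if $X$ is indefinite and $\sigma(X)$ is divisible by $4$. In this case the least number of nodes is $|\sigma(X)|$, and it is attained with five sheets.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem: count} and Theorem~\ref{thm: general}, an oriented covering without cusps exists if and only if some characteristic class satisfies $c^2=-\sigma(X)$, and then $\nu=\sigma(X)$. This is impossible for a definite form. For an indefinite form, Lemma~\ref{lem: squares} shows that it is possible exactly when $-\sigma(X) \equiv \sigma(X)$ modulo $8$.
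\end{proof}

For example, the K3 surface is a simple $5$-fold covering of $S^4$ branched over an orientable surface with $16$ double points, and no simple covering by the K3 surface has an immersed orientable branch surface with fewer.

\subsection{Cuspidal branch surfaces}
A surface with cusps and no nodes is topologically embedded, although it is not locally flat.

\begin{corollary} \label{cor: cusps}
A closed $4$-manifold $X$ with $\sigma(X) \neq 0$ is a simple covering of $S^4$ branched over an orientable surface with only cusps if and only if $X$ is indefinite and $\sigma(X)$ is divisible by $5$. In this case the least number of cusps is $\frac35|\sigma(X)|$, and it is attained with five sheets.
\end{corollary}

\begin{proof}
This time the condition is $5c^2=-3\sigma(X)$. It forces $\sigma(X)=5k$ and $c^2=-3k$ for some integer $k \neq 0$, so $X$ must be indefinite. Conversely, $-3k \equiv 5k$ modulo $8$, so such a class exists by Lemma~\ref{lem: squares}, and $\kappa=3k$.
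\end{proof}

\subsection{The complex projective plane}
By the two corollaries, an oriented covering of $S^4$ by a definite $4$-manifold with $b_2>0$ has singular points of both kinds. The characteristic classes of $\cp$ have squares $k^2$ with $k$ odd, for which $\nu=-\frac12(3+5k^2)$ and $\kappa=\frac32(1+k^2)$. Hence every oriented covering $\cp \to S^4$ has at least four nodes and three cusps, and there is a $5$-fold one with exactly four negative nodes and three positive cusps. In contrast, complex conjugation exhibits $\cp$ as a double covering of $S^4$ branched over an embedded $\mathbb{RP}^2$.

\end{document}
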